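\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ind}{Ind}

\title{Auxiliary covers and a hook length formula for Brauer trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group with a cyclic Sylow $p$-subgroup. We attach an algebraic integer to each vertex of a Brauer tree of $G$ and express the character degrees as products of differences of these integers. The integers are character sums over covers of $\GG_m$ in characteristic $p$ with very small wild ramification. The proof counts covers of the projective line with bad reduction. It does not use the classification of finite simple groups.
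\end{abstract}

\section*{Introduction}

Raynaud \cite{Ra} and Wewers \cite{We1,We2} have described the bad reduction of a $G$-cover of $\PP^1$ when $p$ divides $|G|$ exactly once. The cover is assembled from an auxiliary cover, which involves only the normalizer of a subgroup of order $p$, and from certain wildly ramified covers in characteristic $p$, called tails. Obus \cite{Ob} has extended part of this description to cyclic Sylow subgroups of any order. The tails are the only place where the global structure of $G$ enters, and it is natural to ask how much of that structure they remember.

We show that the tails of smallest conductor determine the character degrees on the Brauer trees of $G$, through a product formula. Two instances of such a formula are classical. By the hook length formula, the $i$th hook character of $S_p$ satisfies
\[
   (p-1)!/\chi_i(1)\;=\;\prod_{j\neq i}|i-j|,\qquad 0\le i,j\le p-1 .
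\]
For finite reductive groups, the unipotent degrees in a block with cyclic defect group are given by the Schur elements of a cyclotomic Hecke algebra, and these are again products of differences, see \cite{BM} and \cite[\S 9]{Cr}. Our result needs neither partitions nor an algebraic group.

\medskip
Let $G$ be a finite group with a nontrivial cyclic Sylow $p$-subgroup $P$. Let $Q\subset P$ be the subgroup of order $p$, and put $C:=C_G(Q)$, $N:=N_G(Q)$ and $m:=|N:C|$. Let $B$ be a $p$-block of $G$ of positive defect whose Brauer tree has $e>1$ edges. A vertex $v$ of the tree carries a character $\chi_v$, which is irreducible or the sum of the exceptional characters. We write $d_v$ for the degree of an irreducible constituent of $\chi_v$. In Section \ref{blocks} we attach to $B$ signs $\eps_v=\pm1$, which alternate along the tree, and a character $\varphi$ of a subgroup of $N$. For the principal block, $e=m$, $\varphi=1$, and the trivial character has sign $+1$.

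\begin{thmA}
There are algebraic integers $z_v\in\QQ(\chi_v,\varphi)$ such that, for every vertex $v$,
\begin{equation}\label{hook}
   \prod_{w\neq v}(z_v-z_w)\;=\;\eps_v\,\frac{|G:C|\,\varphi(1)}{d_v}.
\end{equation}
If $B$ is the principal block, then $A(X):=\prod_v(X-z_v)$ lies in $\ZZ[X]$, and $\QQ(z_v)=\QQ(\chi_v)$.
\end{thmA}

The force of the theorem lies in the rationality and integrality of the $z_v$. For example, the principal $11$-block of $M_{11}$ has degrees $1,10,10,10,45,16$, and \eqref{hook} is solved by
\[
   z\;=\;3,\quad 1,\quad -1+\sqrt{-2},\quad -1-\sqrt{-2},\quad -1,\quad -2 .
\]

The numbers $z_v$ have a geometric meaning. Let $k:=\bar\FF_p$. Consider $G$-covers $h$ of $\GG_{m,k}$, possibly disconnected and with a chosen base point, which are tame at $0$ and whose restriction to the wild inertia group at $\infty$ is the $Q$-cover $y^p-y=t^{1/m}$. By analogy with Kloosterman sheaves, we call them \emph{Kloosterman covers}. Let $g_h\in G$ be the canonical generator of inertia of $h$ at $0$.

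\begin{thmB}
There are finitely many Kloosterman covers. For the principal block, Theorem A holds with
\[
    z_v\;=\;\frac{\eps_v}{|C|}\sum_h\chi_v(g_h).
\]
\end{thmB}

The formula for an arbitrary block is \eqref{zdef} below. In Section \ref{cons} we draw three consequences. The principal block gives rise to a three point cover defined over $\QQ$. The number of its rational characters gives a sharp lower bound for $|G|$. Finally, the affine group $\mathrm{AGL}_1(p)$ is maximal in $S_p$. This last fact is known as a consequence of the classification, but we know of no earlier proof which avoids it.

\medskip
The proof counts $G$-covers of $\PP^1$ in characteristic $0$ having a branch point of order divisible by $p$. Frobenius' formula expresses this count by characters. On the other hand, all these covers have bad reduction and can be sorted by their tails. With suitable weights, the vanishing cycle formula excludes all new tails, and the count for $G$ becomes equal to a count for $N$.

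The method of exchanging tails is due to Raynaud and Wewers. It has been used to count covers in \cite{BO} and to solve the Hurwitz existence problem in prime degree in \cite{SWZ}. Weighted counts of covers with $p$-singular monodromy are also used, modulo powers of $p$, in the preprint \cite{OA} on Alperin's weight conjecture. We use no result of these three papers.

Our results are incomplete in one important respect. One would like to have Theorem A for every block with cyclic defect group, whatever the Sylow subgroup is. We have not been able to prove this, because Lemma \ref{standard}~(i) fails for noncyclic Sylow subgroups.

%------------------------------------------------------------------
\section{Tail covers}\label{sec1}

In this section we classify the local types of tails of conductor at most $1$, and we state what we need from the theory of stable reduction.

\subsection{The group $N$}\label{groupN}

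By Burnside's transfer theorem, $C=M\rtimes P$, where $M$ has order prime to $p$. The quotient $N/M$ is $P\rtimes\ZZ/m$, where $m\mid p-1$ and $\ZZ/m$ acts freely on $P-\{1\}$, see \cite[\S 2.1]{Ob}. Hence the $p$-singular elements of $N$ are those of $C-M$. For such an element $g$ we have $Q\subset\langle g\rangle$. It follows that the $p$-singular classes of $G$ and of $N$ correspond bijectively and have the same centralizers. We identify $Q$ with $\FF_p$. Everything we prove for $G$ also applies to $N$.

\subsection{Standard tails}

Let $\bar K$ be an algebraic closure of the fraction field of $W(k)$. We fix a compatible system of roots of unity in $\bar K$. It determines canonical generators of inertia, over $\bar K$ and at tame points over $k$.

Let $\Pi$ be the quotient of $\pi_1(\GG_{m,k})$ which classifies covers that are tame at $t=0$. Let $I\to\Pi$ be the inertia group at $\infty$, with wild subgroup $I_w$, and let $\Pi'\subset\Pi$ be the closed normal subgroup generated by $I_w$. Tame covers of $\GG_m$ are Kummer covers, so $\Pi/\Pi'$ is the Galois group of $k(t^{1/n};\,p\nmid n)$ over $k(t)$.

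Put $\Sigma:=\{a/(p-1)\mid 1\le a\le p-1\}$. For $s\in\Sigma$, the equation $y_s^p-y_s=t^s$ defines a character $\xi_s:\Pi'\to\FF_p$. The field $L$ generated by all $t^{1/n}$ and all $y_s$ is Galois over $k(t)$ and totally ramified at $\infty$. Let $\gamma\in\Pi$ be the canonical generator of inertia at a point above $0$ where all $y_s$ vanish. Choose $\gamma_\infty\in I$, of order prime to $p$ in the profinite sense, which acts on $L$ as $\gamma$ does. Then
\[
   I=I_w\rtimes\langle\gamma_\infty\rangle,\qquad
   \Pi=\Pi'\rtimes\langle\gamma\rangle=\Pi'\rtimes\langle\gamma_\infty\rangle .
\]
Conjugation by $\gamma$ multiplies $\xi_s$ by a scalar $\alpha_s$, and $s\mapsto\alpha_s$ is an isomorphism $\frac1{p-1}\ZZ/\ZZ\to\FF_p^\times$.

A \emph{local type} is a continuous homomorphism $\rho:I\to G$ with $\rho(I_w)\neq1$. Its \emph{conductor} $\sigma(\rho)$ is its largest ramification jump in the upper numbering. The set of \emph{tails of type $\rho$} is
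\[
    T_G(\rho):=\{\,h:\Pi\to G\ \mid\ h|_I=\rho\,\}.
\]
It classifies $G$-torsors on $\GG_m$, tame at $0$, together with an isomorphism to the torsor $\rho$ over $k((1/t))$. If it is finite and $c$ is a class function on $G$, we put
\[
    \tau_\rho(c):=\sum_{h\in T_G(\rho)}c(h(\gamma)).
\]
Two local types are \emph{equivalent} if they differ by conjugation in $G$ and a substitution $t\mapsto\lambda t$. Equivalent types have the same $\tau_\rho$.

For $n\in N$, let $\sigma(n)\in\Sigma$ be defined by the condition that $n$ acts on $Q$ by $\alpha_{\sigma(n)}$. If $n$ is $p$-regular, the \emph{standard tail} $h_n:\Pi\to N$ is given by
\[
    h_n|_{\Pi'}=\xi_{\sigma(n)},\qquad h_n(\gamma)=n .
\]
It is a Katz--Gabber cover \cite{Ka}. We have $h_n(\gamma_\infty)=n$, and the local type $\rho_n:=h_n|_I$ has conductor $\sigma(n)$.

If $a\in N$, then $\rho_n$ and $\rho_{ana^{-1}}$ are equivalent. Indeed, a rescaling of $t$ which multiplies $t^{\sigma(n)}$ and $y_{\sigma(n)}$ by a suitable element of $\FF_p^\times$ commutes with $\gamma$ and carries $h_{ana^{-1}}$ to $ah_na^{-1}$.

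\begin{lem}\label{standard}
\begin{enumerate}
\item[(i)] A local type $\rho$ with $\sigma(\rho)\le1$ is equivalent to $\rho_n$ for some $p$-regular $n\in N$.
\item[(ii)] We have $T_N(\rho_n)=\{h_n\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The group $\rho(I_w)$ is cyclic, and we may assume that it contains $Q$. Over the tame closure of $k((1/t))$, its quotient of order $p$ is given by an equation $y^p-y=F$. Here $F=\sum a_st^s$ is a finite sum whose exponents are positive and are $p$-adic units, and $F$ is unique up to a factor in $\FF_p^\times$. So $\gamma_\infty$ multiplies $F$ by an element of $\FF_p^\times$. Therefore all exponents of $F$ lie in a single class of $\frac1{p-1}\ZZ/\ZZ$.

The largest exponent is the first positive upper jump $u_1$, so $u_1\ge1/(p-1)$. If $\rho(I_w)\neq Q$, the next jump would be at least $pu_1>1$, by \cite{Sch}. Hence $\rho(I_w)=Q$ and $u_1=\sigma(\rho)\le1$, and $F$ is a monomial. After rescaling $t$ we have $F=t^{\sigma(\rho)}$. Then $\rho=\rho_n$ with $n:=\rho(\gamma_\infty)$.

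(ii) Let $h\in T_N(\rho_n)$. The conjugates of $I_w$ generate $\Pi'$, and $Q$ is normal in $N$, so $h(\Pi')=Q$. The character $h|_{\Pi'}-\xi_{\sigma(n)}$ vanishes on $I_w$ and is multiplied by a scalar under conjugation by $\gamma_\infty$. It therefore vanishes on all conjugates of $I_w$, and $h=h_n$.
\end{proof}

\subsection{Covers with a wild branch point}\label{wild}

Fix $r\ge3$ points $x_1,\dots,x_r\in W(k)$ which are distinct modulo $p$. A \emph{$G$-cover} $f$ will mean a $G$-torsor on $\PP^1_{\bar K}-\{x_1,\dots,x_r\}$, not necessarily connected. Let $g_i$ be the canonical generator of inertia at $x_i$, which is defined up to conjugacy. We call $x_i$ \emph{wild} if $g_i$ is $p$-singular, and \emph{tame} otherwise. Unramified points count as tame. All models are taken over the ring of integers of a sufficiently large finite extension of the fraction field of $W(k)$.

Let $x_i$ be tame, and consider a closed disk around $x_i$ of radius $|a|<1$, with coordinate $t=(x-x_i)/a$. Suppose that $f$ is \'etale at the Gauss valuation of $t$. By Abhyankar's lemma and purity, $f$ then reduces to a torsor on $\GG_{m,k}$ which is tame at $0$, with inertia generator $g_i$. On the disk, $f$ is the unique tame lift of this reduction. If the reduction is wildly ramified at $\infty$, we call the disk a \emph{tail disk}. There is at most one, because on any smaller disk the lift is induced from a Kummer cover.

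\begin{prop}[Raynaud, Obus]\label{vc}
Let $f$ be a $G$-cover for which $x_r$ is wild.
\begin{enumerate}
\item[(i)] Every tame point $x_i$ has a tail disk $D_i$.
\item[(ii)] Let $\sigma_i$ be the conductor at $\infty$ of the reduction on $D_i$ if $x_i$ is tame, and put $\sigma_i:=0$ if $x_i$ is wild. Then
\begin{equation}\label{ineq}
     \sum_{i=1}^r(1-\sigma_i)\;\ge\;2 .
\end{equation}
\item[(iii)] Let $\X$ be the semistable model of $\PP^1$ whose special fiber consists of the original component $Z$ and one component for each $D_i$. Let $\Y$ be its normalization in $f$, and $\Y_Z$ the inverse image of $Z$. Suppose that equality holds in \eqref{ineq}. Then there is a unique locally constant function $y\mapsto Q_y$ from $\Y_Z$ to the set of subgroups of order $p$ of $G$ such that $Q_y$ lies in the inertia group of $y$ for every generic point $y$.
\end{enumerate}
\end{prop}

\begin{proof}
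Choose a large prime $\ell$ and a $\ZZ/\ell$-cover branched at every $x_i$. It suffices to prove the assertions for its product with $f$, since they pass to the quotient by $\ZZ/\ell$. So we may assume that $f$ is branched at every $x_i$. Passing to a component, we may also assume that $f$ is connected.

Consider the stable reduction of $f$, in which the ramification points are kept apart. The following facts are proved in \cite[\S 2.3]{Ob}. A branch point specializes to an \'etale component of the base if and only if it is tame. Every \'etale component is a tail, and the cover is wildly ramified where this tail meets the rest of the curve. The inertia groups of two adjacent components of the cover are $p$-groups, one of which contains the other. This gives (i).

Let $w$ be the number of wild points. The vanishing cycle formula \cite[Theorem 3.14]{Ob} states that
\[
    w-2\;=\;\sum_b(\sigma_b-1),
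\]
where $b$ runs over all \'etale tails and $\sigma_b$ is the conductor. We claim that $\sigma_b>1$ if the tail is new, that is, contains no $x_i$. Consider a component above it, of genus $g$, with decomposition group $H$ and inertia group $H_\infty$ at a node. If $\sigma_b\le1$, the Riemann--Hurwitz formula gives $2g-2\le-2|H:H_\infty|$. The component would be rational, with a single node and no marked point, contrary to stability. This proves the claim and (ii). It also shows that equality holds in \eqref{ineq} only if there is no new \'etale tail.

In that case, every component of the stable reduction lying over $Z$ has a nontrivial cyclic inertia group, and adjacent ones determine the same subgroup of order $p$. The stable model maps to $\Y$ with connected fibers. This proves (iii).
\end{proof}

%------------------------------------------------------------------
\section{Comparing $G$ with $N$}\label{sec2}

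We now turn the auxiliary cover construction into an identity between the centers of the group algebras of $G$ and $N$.

We write $\mathcal Z(G)$ for the center of $\CC G$ and identify a class function $c$ with $\sum_gc(g)g$. Put $\langle c\rangle_G:=c(1)/|G|$. We call $c$ \emph{singular} if it vanishes on the $p$-regular elements. By Riemann's existence theorem,
\begin{equation}\label{RET}
   \langle c_1\cdots c_r\rangle_G\;=\;\sum_f\frac1{|\Aut f|}\prod_{i=1}^rc_i(g_i),
\end{equation}
where $f$ runs over the isomorphism classes of $G$-covers. If $c_r$ is singular, only covers as in Proposition \ref{vc} contribute.

\subsection{Exchanging tails}

Fix a nonempty set $J\subset\{1,\dots,r-1\}$ and disks $D_i$, $i\in J$. We consider the $G$-covers whose tame points are the $x_i$ with $i\in J$, and whose tail disks are the $D_i$. Let $\X$ be the corresponding model. Its special fiber is the disjoint union of the nodes $\nu_i$, of $Z^\circ:=Z-\{\nu_i\}$, and of affine lines $U_i$, for $i\in J$.

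To each of these pieces one attaches the fraction field of the completion of $\X$ along it. To each branch at a node one attaches a complete discretely valued field. The patching theorem says that giving a $G$-torsor over the function field of $\X$ is equivalent to giving $G$-torsors over the fields of the pieces, with isomorphisms over the fields of the branches. See \cite[Theorems 6.4 and 7.1]{HH} and \cite[\S3]{HHK}.

The \emph{outer datum} $o$ of a cover consists of the torsors attached to $Z^\circ$ and to the nodes, with the isomorphisms along the branches lying on $Z$. It determines the classes $g_i$ for $i\notin J$. Along the branch of $U_i$ at $\nu_i$ it gives an unramified torsor. This amounts to a torsor over the residue field $k((1/t))$, hence to a local type $\rho_i(o)$.

\begin{lem}\label{exchange}
Let $o$ be the outer datum of a cover as above. Consider pairs consisting of such a cover $f$ and an isomorphism of its outer datum with $o$. Reduction on the disks $D_i$ is a bijection from the isomorphism classes of these pairs to $\prod_{i\in J}T_G(\rho_i(o))$. In particular, the sets $T_G(\rho_i(o))$ are finite.
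\end{lem}

\begin{proof}
By patching, a pair amounts to a torsor on each disk, tame on the formal disk and branched only at $x_i$, together with an isomorphism to $o$ along the branch. Such torsors lift uniquely from $U_i$. Isomorphisms of unramified torsors lift uniquely from $k((1/t))$. The patched torsor is unramified outside $x_1,\dots,x_r$, because this can be checked on each piece. Finiteness follows because there are only finitely many $G$-covers and $\Aut o$ is finite.
\end{proof}

The pairs in the lemma have no nontrivial automorphisms. Hence the covers with outer datum $o$ contribute
\begin{equation}\label{weight}
   \frac1{|\Aut o|}\ \prod_{i\notin J}c_i(g_i)\ \prod_{i\in J}\tau_{\rho_i(o)}(c_i)
\end{equation}
to the sum \eqref{RET}.

\begin{cor}\label{finite}
For every $p$-regular $n\in N$, the set $T_G(\rho_n)$ is finite.
\end{cor}

\begin{proof}
Let $q$ generate $Q$, and take an $N$-cover with $r=3$ and inertia generators $n$, $n^{-1}q^{-1}$, $q$. By \eqref{ineq} we have $\sigma_1\le1$. By Lemma \ref{standard}, applied to $N$, the tail at $x_1$ is standard up to conjugation and rescaling. Its inertia generator at $0$ is conjugate to $n$, so its local type is equivalent to $\rho_n$. Now induce the cover to $G$ and apply Lemma \ref{exchange}.
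\end{proof}

\subsection{The comparison theorem}

We define a linear map $\mathcal Z(G)\to\mathcal Z(N)$, $c\mapsto c^\flat$, and a function $\delta$ on $N$, by
\[
\begin{array}{lll}
   c^\flat(n):=\tau_{\rho_n}(c), & \delta(n):=1-\sigma(n), & \text{if $n$ is $p$-regular,}\\[.5ex]
   c^\flat(n):=c(n), & \delta(n):=1, & \text{if $n$ is $p$-singular.}
\end{array}
\]
Modulo $\ZZ$, the function $\delta$ induces an injective homomorphism $N/C\to\QQ/\ZZ$. So for $0<d<1$ the set $N_d:=\delta^{-1}(d)$ is empty or a coset of $C$, and $N_d^{-1}=N_{1-d}$.

The \emph{degree} of $c$ is the maximum of $\delta$ on the support of $c^\flat$, or $-\infty$ if $c^\flat=0$. It is at most $1$. If $c$ is singular, then $c^\flat=c|_N$. If $G=N$, then $c^\flat=c$ for all $c$, by Lemma \ref{standard}~(ii).

\begin{thm}\label{compare}
Let $c_1,\dots,c_r\in\mathcal Z(G)$, where $r\ge3$ and $c_r$ is singular. Suppose that $\deg c_i\le a_i$ for real numbers $a_i\ge0$ with $\sum_ia_i\le2$. Then
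\[
     \langle c_1\cdots c_r\rangle_G\;=\;\langle c_1^\flat\cdots c_r^\flat\rangle_N .
\]
\end{thm}

\begin{proof}
If $x_i$ is wild and $c_i(g_i)\ne0$, then $a_i\ge1$. Since $r\ge3$, covers without a tame point do not contribute to \eqref{RET}.

Let $o$ be an outer datum whose weight \eqref{weight} is not zero. We claim that $1-\sigma_i\le a_i$ for all $i$. For wild points we have just seen this. For tame points with $\sigma_i\le1$ it follows from Lemma \ref{standard}~(i) and the definition of the degree. If $\sigma_i>1$, it holds because $a_i\ge0$. Comparing with \eqref{ineq}, we find that $\sum a_i=2$ and $\sigma_i=1-a_i$ for all $i$. Call outer data with these properties \emph{extremal}. In the same way, only extremal outer data for $N$ contribute to the right hand side.

Induction from $N$ to $G$ sends extremal data to extremal data. We show that it is an equivalence of groupoids. Let $o$ be extremal for $G$. The function $y\mapsto Q_y$ of Proposition \ref{vc}~(iii) splits $\Y_Z$ into open and closed subsets. These are permuted transitively by $G$, and the one belonging to $Q$ has stabilizer $N$. The corresponding idempotents lift to the completions along $Z^\circ$ and at the nodes, compatibly along the branches. Thus $o=\Ind_N^Go_N$. The datum $o_N$ is functorial in $o$, since isomorphisms preserve inertia groups.

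The local types of $o_N$ have conductor at most $1$. By Lemma \ref{standard}~(i) we can patch standard tails into $o_N$. So $o_N$ is the outer datum of an $N$-cover, the auxiliary cover. As $Q$ is the only subgroup of order $p$ of $N$, the functor $o\mapsto o_N$ is inverse to induction.

It remains to compare the weights. If $\rho_i(o_N)$ is equivalent to $\rho_n$, then the $i$th factor of \eqref{weight} is $c_i^\flat(n)$ for both $o$ and $o_N$. At the wild points the factors agree by definition.
\end{proof}

We write $\omega_\chi$ for the central character of an irreducible character $\chi$.

\begin{cor}\label{onto}
The map $c\mapsto c^\flat$ is surjective.
\end{cor}

\begin{proof}
Suppose $c^\flat=0$, and let $\pi$ be singular. Theorem \ref{compare}, with $(a_1,a_2,a_3)=(0,1,1)$, gives $\langle cc'\pi\rangle_G=0$ for all $c'$. Hence $c\pi=0$. An irreducible character $\chi$ of positive defect does not vanish on all $p$-singular elements, so $\omega_\chi(c)=0$. The rank of our map is therefore at least the number of irreducible characters of $G$ of positive defect. By Dade's theorem, recalled in the next section, this number is the class number of $N$.
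\end{proof}

%------------------------------------------------------------------
\section{The hook length formula}\label{sec3}

We apply Theorem \ref{compare} to the powers of a single element of degree $1/e$. Its eigenvalues on $B$ satisfy \eqref{hook}. A second application identifies these eigenvalues with character sums.

\subsection{Blocks}\label{blocks}

We use the following facts, see \cite{Da} and \cite[Chapter VII]{Fe}. Brauer's correspondence is a bijection $B\leftrightarrow b$ between the blocks of $G$ of positive defect and the blocks of $N$. It preserves the defect group $D$ and the inertial index $e$. Each of $B$ and $b$ has $e$ nonexceptional characters and $\mu:=(|D|-1)/e$ exceptional ones. (If $\mu=1$, any one character of $B$ may be called exceptional.) The exceptional characters agree on $p$-regular elements. The projective indecomposable characters are the sums $\chi_v+\chi_w$ for adjacent vertices $v,w$.

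The singular part of a class function of $B$ belongs to $B$. By Section \ref{groupN} and Brauer's second main theorem, restriction to $N$ is an isometry from the singular class functions of $B$ onto those of $b$.

From now on $e>1$. Let $\theta$ be an irreducible character of $M$ lying under $b$, with stabilizer $N_\theta$. Then $N_\theta/M$ is the Frobenius group $D\rtimes\ZZ/e$. Its Sylow subgroups are cyclic, so $\theta$ extends to a character $\hat\theta$ of $N_\theta$. The irreducible characters of $b$ are the $\Ind_{N_\theta}^N(\hat\theta\lambda)$, with $\lambda$ irreducible on $N_\theta/M$. We put
\[
    N_b:=CN_\theta=\delta^{-1}(\tfrac1e\ZZ),\qquad
    \varphi:=\Ind_{N_\theta}^{N_b}\hat\theta,\qquad
    \psi:=\Ind_{N_b}^N\varphi .
\]
All characters of $b$ vanish outside the normal subgroup $N_b$. The nonexceptional ones are $\psi\eta^j$, $0\le j<e$, where $\eta(n):=\exp(2\pi i\,\delta(n))$. Their degree is $\psi(1)=m\varphi(1)/e$. For the principal block we take $\hat\theta=1$.

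Choose alternating signs $\eps_v$ on the tree of $B$, and put
\[
     \pi_B:=\sum_v\frac{\eps_v\,\chi_v}{(\chi_v,\chi_v)} .
\]
This function is orthogonal to all projective characters, hence singular. Its square norm is $e+1/\mu=|D|/\mu$. The span of the $\chi_v$ is generated by $\pi_B$ and the projective characters. So the singular part of $\chi_v$ is
\begin{equation}\label{singpart}
     \chi_v^{\rm sing}=\eps_v\,\frac{\mu}{|D|}\,\pi_B .
\end{equation}
Define $\pi_b$ in the same way, giving the sign $+1$ to the characters $\psi\eta^j$.

\begin{lem}\label{signs}
We have $\pi_B|_N=\pm\pi_b$.
\end{lem}

\begin{proof}
Let $\chi'$ be the component in $b$ of $\chi_v|_N$, for some $v$. Its singular part is $\chi_v^{\rm sing}|_N$ and has square norm $\mu/|D|<1/2$. The difference of two exceptional characters of $b$ is singular, of square norm $2$. Its scalar product with $\chi'$ is therefore an integer of absolute value less than $1$, hence zero. Thus $\chi'$ is an integral combination of the vertex characters of $b$. By \eqref{singpart} for $b$, its singular part is an integral multiple of $\mu\pi_b/|D|$. Comparing norms gives the result.
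\end{proof}

We fix the signs $\eps_v$ by requiring $\pi_B|_N=\pi_b$.

For a class function $F$, put $F^*(g):=F(g^{-1})$. The center $\mathcal Z(B)$ of the block is spanned by the $\chi^*$ with $\chi$ in $B$, and
\begin{equation}\label{frob}
    \langle cF^*\rangle_G=\frac1{|G|}\sum_\chi(F,\chi)\,\chi(1)\,\omega_\chi(c).
\end{equation}

\begin{lem}\label{degree}
If $c\in\mathcal Z(B)$ vanishes on the $p$-singular elements, then $\deg c\le1-1/e$.
\end{lem}

\begin{proof}
We may assume that $d:=\deg c$ is positive. Then $0<d<1$. Let $c_d\neq0$ be the part of $c^\flat$ supported on $N_d$.

Let $B'\ne B$ be a block of positive defect, with correspondent $b'$, and let $\pi\in\mathcal Z(B')$ be singular. Then $c\pi=0$. Let $c'\in\mathcal Z(N)$ be supported on $N_{1-d}$, and lift it to $\mathcal Z(G)$ by Corollary \ref{onto}. Theorem \ref{compare} gives $\langle c^\flat c'\pi^\flat\rangle_N=0$. Since $\pi^\flat$ is supported on $C$, this says that $\langle c_d\pi^\flat c'\rangle_N=0$. Now $c_d\pi^\flat$ is supported on $N_d$ and $c'$ is arbitrary, so $c_d\pi^\flat=0$.

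Here $\pi^\flat$ can be any singular element of $\mathcal Z(b')$. Hence $\omega_\chi(c_d)=0$ for all $\chi$ in $b'$. We conclude that $c_d\in\mathcal Z(b)$. So $c_d$ is supported on $N_b$, and $d\in\frac1e\ZZ$.
\end{proof}

\subsection{The proof of Theorems A and B}

Let $\K$ be the set of homomorphisms $h:\Pi\to G$ which agree with $\xi_{1/e}$ on $I_w$. It is the disjoint union of the sets $T_G(\rho_n)$ for $n\in N_{1-1/e}$, where $n=h(\gamma_\infty)$. By Corollary \ref{finite} it is finite. For $e=m$ it is the set of Kloosterman covers. We define
\begin{equation}\label{zdef}
    z_v:=\frac{\eps_v}{|C|}\sum_{h\in\K}\overline{\varphi(h(\gamma_\infty))}\;\chi_v(h(\gamma)).
\end{equation}
Clearly $z_v\in\QQ(\chi_v,\varphi)$.

\medskip\noindent
\textbf{Step 1: an element of degree $1/e$.} Let $\zeta:=\exp(2\pi i/e)$, and let $E_j\in\mathcal Z(N)$ be the idempotent of $\psi\eta^j$. Then
\[
    u:=\sum_{j=0}^{e-1}\zeta^jE_j=\frac{e\,\psi(1)}{|N|}\sum_{n\in N_{1/e}}\psi(n^{-1})\,n .
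\]
By Corollary \ref{onto} there is $y\in\mathcal Z(G)$ with $y^\flat=u$. It has degree $1/e$ and vanishes on the $p$-singular elements. So $\omega_\chi(y)$ has the same value $y_v$ for all constituents $\chi$ of $\chi_v$. By \eqref{frob},
\[
    \langle y^a\pi_B^*\rangle_G=\frac1{|G|}\sum_v\eps_vd_v\,y_v^a .
\]
For $a=0$ and $a=1$ the left hand side is zero, because $\pi_B$ is singular. For $2\le a\le e$ we apply Theorem \ref{compare}, with $r=a+1$, and find that it equals
\[
    \langle u^a\pi_b^*\rangle_N=\frac{\psi(1)}{|N|}\sum_{j=0}^{e-1}\zeta^{ja}.
\]
Since $e\psi(1)/|N|=\varphi(1)/|C|$, we obtain
\[
    \sum_v\eps_vd_v\,y_v^a=
    \begin{cases}
       0 & \text{for } 0\le a<e,\\
       |G:C|\,\varphi(1) & \text{for } a=e .
    \end{cases}
\]
Hence $\sum_w\eps_wd_wF(y_w)=|G:C|\,\varphi(1)$ for every monic polynomial $F$ of degree $e$. Taking $F=\prod_{w\ne v}(X-y_w)$, we see that the numbers $y_v$ satisfy \eqref{hook}.

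\medskip\noindent
\textbf{Step 2: identification with the character sums.} Let $v,w$ be adjacent vertices, and put $c:=(\chi_v+\chi_w)^*$. Projective characters vanish on $p$-singular elements, so $\deg c\le1-1/e$ by Lemma \ref{degree}. Theorem \ref{compare} gives
\[
     \langle y\,c\,\pi_B^*\rangle_G=\langle u\,c^\flat\pi_b^*\rangle_N .
\]
By \eqref{frob}, the left hand side is $\eps_v(y_v-y_w)$. Since $u\pi_b^*=|N|u/\psi(1)$, the right hand side is
\[
    \frac{e}{|N|}\sum_{n\in N_{1-1/e}}\psi(n)\,c^\flat(n)
    \;=\;\frac1{|C|}\sum_{n\in N_{1-1/e}}\varphi(n)\,c^\flat(n)
    \;=\;\eps_v(\bar z_v-\bar z_w).
\]
For the first equality we have used that $\psi|_{N_b}$ is the sum of $m/e$ conjugates of $\varphi$ under $N$. The tree is connected, so $y_v-\bar z_v$ does not depend on $v$. The right hand side of \eqref{hook} is real. Therefore the $z_v$ satisfy \eqref{hook}.

\medskip\noindent
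\textbf{Step 3: integrality.} We group the terms of \eqref{zdef} as in \cite{GR}. Fix $h\in\K$, and put $n:=h(\gamma_\infty)$ and $g:=h(\gamma)$. Let $H$ be the centralizer of $h(\Pi')$ in $G$. We have $H\subset C$, since $Q\subset h(\Pi')$.

For $a\in H$, the element $na$ lies in $N-C$ and is therefore $p$-regular. So there is a unique $h_a\in\K$ which agrees with $h$ on $\Pi'$ and sends $\gamma_\infty$ to $na$. It sends $\gamma$ to $ga$, and every extension of $h|_{\Pi'}$ is of this form.

The group $C$ acts on $\K$ by conjugation and preserves the summands of \eqref{zdef}. The orbit of $h|_{\Pi'}$ has $|C:H|$ elements. Up to sign, the members of $\K$ whose restriction lies in this orbit contribute
\[
     \frac1{|H|}\sum_{a\in H}\overline{\varphi(na)}\,\chi_v(ga)
\]
to $z_v$. As $gn^{-1}\in h(\Pi')$, the element $(n,g)\in N_b\times G$ normalizes the diagonal copy of $H$. The displayed number is its trace on the $H$-invariants of the representation with character $\bar\varphi\otimes\chi_v$. This is a sum of roots of unity. Hence $z_v$ is an algebraic integer.

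\medskip\noindent
\textbf{Step 4: the principal block.} Here $\varphi=1$, and \eqref{zdef} is the formula of Theorem B. By \eqref{singpart}, applied to the trivial character, $\pi_B$ takes rational values. So the absolute Galois group of $\QQ$ permutes the $\chi_v$ and preserves the signs. By \eqref{zdef} it permutes the $z_v$ in the same way. The $z_v$ are pairwise distinct, by \eqref{hook}. It follows that $A\in\ZZ[X]$ and $\QQ(z_v)=\QQ(\chi_v)$. This completes the proof of Theorems A and B. \qed

\subsection{Consequences}\label{cons}

In this subsection $B$ is the principal block and $m>1$.

\begin{cor}\label{belyi}
The function $\beta:=\prod_v(X-z_v)^{\eps_vd_v}$ lies in $\QQ(X)$, and the map $\beta:\PP^1\to\PP^1$ is branched only over $0$, $1$ and $\infty$.
\end{cor}

\begin{proof}
Rationality follows from Step 4. By \eqref{hook} we have $d\beta/\beta=|G:C|\,dX/A(X)$. So the only critical points are among the $z_v$ and $\infty$. Since $\sum\eps_vd_v=0$, we have $\beta(\infty)=1$.
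\end{proof}

The dessin of $\beta$ is a weighted plane tree in the sense of \cite{PZ}, with vertex weights $d_v$. So is the Brauer tree, if its edges are weighted by the dimensions of the simple modules. We do not know whether these two trees always coincide.

\begin{cor}
If $s$ of the characters $\chi_v$ are rational, then $|G:C|\ge(s-1)!$. Equality holds for $G=S_p$.
\end{cor}

\begin{proof}
The corresponding $z_v$ are distinct rational integers. Evaluate \eqref{hook} at the largest of them. The rational vertices contribute a factor of at least $(s-1)!$, and the product of the remaining factors is a nonzero integer.
\end{proof}

\begin{cor}
For $p\ge5$, the group $\mathrm{AGL}_1(p)$ is a maximal subgroup of $S_p$.
\end{cor}

\begin{proof}
Let $\mathrm{AGL}_1(p)\subset G\subsetneq S_p$. Then $C=Q$, $N=\mathrm{AGL}_1(p)$ and $m=p-1$, and $B$ is the only block of positive defect. Also $G\not\supset A_p$, since $N$ contains an odd permutation.

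A Kloosterman cover $h$ defines a connected cover of $\PP^1_k$ of degree $p$. It is totally ramified at $\infty$, with different exponent $(p-1)(1+1/m)=p$. If it has genus $g$, then $h(\gamma)$ has $2-2g$ cycles, by the Riemann--Hurwitz formula. So $g=0$, and there are two cycles, of coprime lengths $a<a'$.

If $a>1$, then $h(\gamma)^{a'}$ is a cycle of length $a<p/2$. A primitive group of degree $p$ containing such a cycle contains $A_p$, by Marggraff's theorem \cite[Theorem 13.5]{Wi}. Hence $a=1$, and the cover is $t=\lambda x^{p-1}(x-1)$. With $x'=1/x$ this becomes $tx'^p+\lambda x'=\lambda$, whose Galois group is affine. So $h$ takes values in $N$. By Lemma \ref{standard}~(ii), $h$ is a standard tail.

Theorem B now gives $z_v=\eps_v\chi_v(n)$, where $n$ is a $(p-1)$-cycle. The nontrivial constituent $\chi_w$ of the permutation character is irreducible of degree $p-1$ and vanishes at $n$. So $z_w=0$. The other $p-1$ numbers satisfy $\sum|z_v|^2\le|C_G(n)|=p-1$. By the inequality between the arithmetic and the geometric mean, their product has absolute value at most $1$. Formula \eqref{hook} at $w$ gives $|G|\le p(p-1)$, that is, $G=N$.
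\end{proof}

\subsection{The case $G=J_1$}

As a last illustration, take Janko's first group and $p=19$. Here $m=6$ and $|G:C|=9240$. The following numbers solve \eqref{hook}, as one checks by multiplying out. The two irrational columns stand for two vertices each.
\[
\begin{array}{c|ccccc}
   d_v & 1 & 56 & 77 & 77 & 120\\ \hline
   z_v & 4 & \tfrac12(1\pm\sqrt5) & -1\pm\sqrt5 & -2 & -3\\[.5ex]
   \prod_{w\ne v}(z_v-z_w) & 9240 & -165 & 120 & 120 & -77
\end{array}
\]
At the trivial character the formula reads $|J_1|=19\cdot11\cdot20\cdot6\cdot7$.

\begin{thebibliography}{99}

\bibitem{BO} I.~Bouw and B.~Osserman. Some 4-point Hurwitz numbers in positive characteristic. \emph{Trans. Amer. Math. Soc.} 363, 2011.

\bibitem{BM} M.~Brou\'e and G.~Malle. Zyklotomische Heckealgebren. \emph{Ast\'erisque} 212, 1993.

\bibitem{Cr} D.~Craven. Perverse equivalences and Brou\'e's conjecture II: the cyclic case. arXiv:1207.0116.

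\bibitem{Da} E.~Dade. Blocks with cyclic defect groups. \emph{Ann. of Math.} 84, 1966.

\bibitem{Fe} W.~Feit. \emph{The representation theory of finite groups}. North-Holland, 1982.

\bibitem{GR} C.~Gordon and F.~Rodriguez-Villegas. On the divisibility of $\#\mathrm{Hom}(\Gamma,G)$ by $|G|$. \emph{J. Algebra} 350, 2012.

\bibitem{HH} D.~Harbater and J.~Hartmann. Patching over fields. \emph{Israel J. Math.} 176, 2010.

\bibitem{HHK} D.~Harbater, J.~Hartmann and D.~Krashen. Local-global principles for torsors over arithmetic curves. \emph{Amer. J. Math.} 137, 2015.

\bibitem{Ka} N.~Katz. Local-to-global extensions of representations of fundamental groups. \emph{Ann. Inst. Fourier} 36, 1986.

\bibitem{Ob} A.~Obus. Vanishing cycles and wild monodromy. \emph{Int. Math. Res. Not.}, 2012. arXiv:0910.0676.

\bibitem{OA} OpenAI. The blockwise Alperin weight conjecture. Preprint, 2026.

\bibitem{PZ} F.~Pakovich and A.~Zvonkin. Minimum degree of the difference of two polynomials over $\QQ$, and weighted plane trees. \emph{Selecta Math.} 20, 2014.

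\bibitem{Ra} M.~Raynaud. Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 32, 1999.

\bibitem{Sch} H.~L.~Schmid. Zur Arithmetik der zyklischen $p$-K\"orper. \emph{J. Reine Angew. Math.} 176, 1937.

\bibitem{SWZ} J.~Song, H.~Wen and Z.~Zhang. The Hurwitz existence problem in prime degree. arXiv:2609.20572.

\bibitem{We1} S.~Wewers. Reduction and lifting of special metacyclic covers. \emph{Ann. Sci. \'Ecole Norm. Sup.} 36, 2003.

\bibitem{We2} S.~Wewers. Three point covers with bad reduction. \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem{Wi} H.~Wielandt. \emph{Finite permutation groups}. Academic Press, 1964.

\end{thebibliography}
\end{document}
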